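\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal regularity of geodesics in corank one]{Optimal regularity of geodesics in sub-Riemannian manifolds of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all geodesics of a smooth sub-Riemannian manifold of corank one, in particular of dimension three, are of class $C^{1,1/3}$, whatever the step, and that the exponent $1/3$ is optimal. For real-analytic distributions in dimension three, the optimal interior regularity is $C^{1,1}$.
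\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sub-Riemannian geodesics can branch and can fail to be smooth. Normal branching was discovered in \cite{MR}, strictly abnormal branching in \cite{RSS}, and the branching of regular abnormal geodesics is characterized in \cite{RST}. The curves of \cite{MR,RST} are smooth, since they are projections of orbits of smooth vector fields. A general abnormal geodesic solves no such equation, and its regularity is a long-standing problem, see \cite{Agr,Mont}. Non-smooth minimizers already occur for polynomial structures on $\R^3$: they are $C^2$ but not $C^3$ in \cite{CJMRSSS,RSS} (see also \cite{Soc}), and $C^{1,1}$ but not $C^2$ in \cite{CLN}. The last paper also contains an example in $\R^4$ whose velocity has H\"older exponent $1/2$, and announces arbitrarily small exponents in Carnot groups of large step.

In the positive direction, minimizers have no corners \cite{LM,HL}, they admit tangent lines \cite{MPV}, and their velocity is H\"older continuous in an integral sense \cite{LZ}. They are $C^1$ in rank two and step at most four \cite{BCJPS}, in certain structures with commutativity assumptions \cite{Monti,LPS}, and for real-analytic distributions in dimension three \cite{BFPR}. The last result uses resolution of singularities. To our knowledge, $C^1$ regularity was not known for smooth structures in dimension three, and no H\"older exponent independent of the structure was known in the analytic case.

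In this paper we solve the regularity problem for distributions of corank one, that is, for bracket-generating hyperplane fields. For every such smooth distribution, in any dimension and of any step, and for every smooth metric, \emph{all geodesics are of class $C^{1,1/3}$}, endpoints included (Theorem~\ref{th:main}). The proof follows the cut-and-correct scheme of \cite{LM,HL,Monti,MPV}: we replace a short arc by its chord and restore the final point elsewhere. The main observation is that, if the curvature of the distribution vanishes to order $\mu$ along the curve, then it vanishes to order $\mu$ at \emph{both} ends of every chord. The error produced by the cut is thus governed by $2\mu$, whereas the price of the correction is governed by $\mu$. This gives the exponent $1/5$, and an analysis of the cases $\mu=1,2$ raises it to $1/3$.

In Section~\ref{sec:analytic} we show that, for real-analytic distributions in dimension three, geodesics are $C^{1,1}$ in the interior and $C^{1,1/2}$ up to the endpoints (Theorem~\ref{th:analytic}). The interior statement is optimal by the three-dimensional example of \cite{CLN}. As a consequence, we bound the rate at which branching geodesics separate.

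In Section~\ref{sec:example} we construct a smooth structure on $\R^3$ with a length minimizer that is not $C^{1,\beta}$ near an interior point, for any $\beta>1/3$ (Theorem~\ref{th:example}). Hence $1/3$ is the optimal exponent in corank one, in every dimension.

\section{Preliminaries}\label{sec:prel}

Let $M$ be a smooth manifold of dimension $k+1\ge3$, let $\Delta$ be a smooth bracket-generating distribution of rank $k$, and let $g$ be a smooth metric on $\Delta$. Length minimizers are parametrized with unit speed, and a \emph{geodesic} is a curve that is locally a length minimizer. We use three classical facts; for the first two see \cite{AS,ABB}.
\begin{itemize}
\item \emph{Goh condition.} A length minimizer is either normal, hence smooth, or it has a nowhere vanishing lift to $T^*M$ that annihilates $\Delta+[\Delta,\Delta]$.
\item \emph{Ball-box estimate.} If $\Delta$ has step $s$ at $q$, then in coordinates $d(q,q')\le C|q-q'|^{1/s}$ for $q'$ near $q$.
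\item \emph{Campanato's criterion.} Let $0<\beta<1$. If the $L^2$ mean oscillation of a function on every short subinterval $I$ of $[0,T]$ is at most $C|I|^\beta$, then the function is $\beta$-H\"older on $[0,T]$.
\end{itemize}

Regularity is a local question. We therefore fix a length minimizer $\gamma=(x,z):[0,T]\to\R^k\times\R$, contained in a chart where $\Delta$ is spanned by
\[
X_i=\partial_{x_i}+\alpha_i(x,z)\partial_z,\qquad i=1,\dots,k.
\]
We set $u=\dot x$ and regard $g_q$ as a scalar product on $\R^k$. A Lipschitz curve in $\R^k$ has a unique horizontal lift through each point above it. By Gronwall's lemma, the vertical gap between two lifts of the same curve keeps its sign and changes by a bounded factor, and the lengths of the two lifts differ by at most a constant times the gap.

\begin{notation}
For $v\in\R^k$ let $X_v=\sum_iv_iX_i$. The \emph{curvature} is the field $B$ of skew forms on $\R^k$ defined by $[X_v,X_w]=B(v,w)\partial_z$. Expressions such as $X_v^jB$ denote derivatives of the coefficients of $B$, with $v$ frozen. We write $a\lesssim b$ or $a=O(b)$ for bounds whose constants may depend on the structure and on $\gamma$.
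\end{notation}

The Jacobi identity reads
\begin{equation}\label{eq:bianchi}
\sum_{\rm cyclic}(X_aB)(b,c)=\sum_{\rm cyclic}(\partial_z\alpha\cdot a)\,B(b,c),\qquad a,b,c\in\R^k .
\end{equation}
Moreover $X_aX_bB=X_bX_aB$ at every zero of $B$.

\begin{definition}
The \emph{order} of a point $q$ is the least $j\ge0$ such that $X_{i_1}\cdots X_{i_j}B(q)\ne0$ for some indices. We denote by $\mu$ the minimum of the order along $\gamma$.
\end{definition}

A bracket of length $j+2$ is a multiple of $\partial_z$, whose coefficient is a $j$-th horizontal derivative of an entry of $B$ plus a combination of lower ones. So the step at a point is its order plus two, and $\mu<\infty$. The set of times at which the order equals $\mu$ is open in $[0,T]$. By the Goh condition, $\mu\ge1$ unless $\gamma$ is smooth.

\subsection{Variations}
Let $x_r:[0,s_1]\to\R^k$ be Lipschitz curves depending smoothly on $r$, and let $\gamma_r=(x_r,z_r)$ be their lifts from a common initial point. Set $\zeta=\partial_rz_r-\alpha(\gamma_r)\cdot\partial_rx_r$. Differentiating $\dot z_r=\alpha(\gamma_r)\cdot\dot x_r$ in $r$ gives
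\begin{equation}\label{eq:zeta}
\partial_r\gamma_r=X_{\partial_rx_r}+\zeta\,\partial_z,\qquad
\dot\zeta=(\partial_z\alpha\cdot\dot x_r)\,\zeta+B(\partial_rx_r,\dot x_r),\qquad\zeta(0)=0 .
\end{equation}

A \emph{variation} is a Lipschitz map $w:[0,T]\to\R^k$ that vanishes at $0$ and $T$ and has $\int|\dot w|$ small. Let $\gamma_w$ be the lift of $x+w$ from $\gamma(0)$, and define $S(w)\in\R$ by $\gamma_w(T)=\gamma(T)+S(w)\partial_z$. By \eqref{eq:zeta},
\begin{equation}\label{eq:S}
\frac{d}{dr}S(rw)=\int_0^T\rho_r\,B_{\gamma_{rw}}(w,u+r\dot w)\,dt,\qquad
\rho_r(t)=\exp\int_t^T\partial_z\alpha(\gamma_{rw})\cdot(u+r\dot w).
\end{equation}
If $h=\max|w|$ and $|r|\le1$, then
\begin{equation}\label{eq:taylor}
B_{\gamma_{rw}(t)}=\frac{r^\mu}{\mu!}\,X_{w(t)}^\mu B(\gamma(t))+O(h^{\mu+1}).
\end{equation}
Indeed, let $b$ be the maximum of $|B_{\gamma_{rw}(t)}|$ over $r$ and $t$. By \eqref{eq:zeta}, $\gamma_{rw}(t)=e^{rX_{w(t)}}\gamma(t)+O(hb)$. Taylor's formula gives first $b\lesssim h^\mu+hb$, and then \eqref{eq:taylor}.

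\begin{definition}
We call $p\in(0,1]$ a \emph{correction exponent} of $\gamma$ if there are $C,\tau_0>0$ such that
\begin{equation}\label{eq:corr}
\int_Ig_{\gamma_w}(u+\dot w,u+\dot w)\,dt\ \ge\ |I|-C|S(w)|^p
\end{equation}
for every interval $I$ with $|I|\le\tau_0$ and every variation $w$ supported in $I$ with $\int|\dot w|\le\tau_0$.
\end{definition}

The left-hand side of \eqref{eq:corr} is at least $2L(\gamma_w|_I)-|I|$, where $L$ denotes length. It is therefore enough to check that $L(\gamma_w|_I)\ge|I|-C|S(w)|^p$.

\begin{lemma}\label{lem:corr}
The number $1/(\mu+2)$ is a correction exponent.
\end{lemma}

\begin{proof}
Fix two distinct times of order $\mu$. If $I$ is short, one of them, say $t_*$, is not in $I$. Lift $x+w$ forward from $\gamma(0)$ on $[0,t_*]$, and backward from $\gamma(T)$ on $[t_*,T]$. At time $t_*$, one lift is at $\gamma(t_*)$ and the other is at vertical distance $O(|S(w)|)$ from it. By the ball-box estimate we can join them with length $O(|S(w)|^{1/(\mu+2)})$. The resulting curve has length $T-|I|+L(\gamma_w|_I)+O(|S(w)|^{1/(\mu+2)})$, and this is at least $T$.
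\end{proof}

\section{H\"older continuity of the velocity}

\begin{theorem}\label{th:main}
In a smooth sub-Riemannian manifold of corank one, every geodesic $\gamma:[0,T]\to M$ is of class $C^{1,1/3}$ on $[0,T]$.
\end{theorem}

We work in the setting of Section~\ref{sec:prel} and assume $\mu\ge1$. Since $\dot z=\alpha(\gamma)\cdot u$, it suffices to prove that $u$ is $\frac13$-H\"older. Cutting along chords settles the case $\mu\ge3$. Better correction exponents settle the case $\mu=2$ and part of the case $\mu=1$. What remains is treated by a blow-up argument.

\subsection{Cutting along chords}
For a short interval $I=[t_0,t_0+\tau]$, let $\bar u$ be the mean of $u$ on $I$, and define the \emph{excess} $\theta\ge0$ by
\[
\theta^2=\frac1\tau\int_I|u-\bar u|^2dt .
\]
Let $w_I$ be the variation supported in $I$ with $\dot w_I=\bar u-u$ on $I$. It replaces $x|_I$ by its chord. On $I$ we have $|\gamma_{w_I}-\gamma|\lesssim\theta\tau$. Moreover $\int_Ig_\gamma(\bar u,u-\bar u)=O(\theta\tau^2)$, because $g_\gamma$ is Lipschitz in $t$ and $u-\bar u$ has zero mean. Hence
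\[
\int_Ig_{\gamma_{w_I}}(\bar u,\bar u)=\tau-\int_Ig_\gamma(u-\bar u,u-\bar u)+O(\theta\tau^2),
\]
and for every correction exponent $p$ we obtain
\begin{equation}\label{eq:cut}
\theta^2\tau\lesssim\theta\tau^2+|S(w_I)|^p .
\end{equation}

\begin{lemma}\label{lem:chord}
It holds $|S(w_I)|\lesssim\theta\,\tau^{2\mu+2}$.
\end{lemma}

\begin{proof}
For $t\in I$ let $v(t)=x(t)-x(t_0)$, and let $c_t(s)=e^{sX_{v(t)}}\gamma(t_0)$, $s\in[0,1]$, be the lifted chord. Write $c_t(1)=\gamma(t)+\delta(t)\partial_z$ and $\bar\delta=\max_I|\delta|$.

The function $f(s)=B(c_t(s))$ satisfies $f^{(j)}=X_{v(t)}^jB(c_t)$. The horizontal derivatives of $B$ of order less than $\mu$ vanish both at $\gamma(t_0)$ and at $\gamma(t)$. Therefore
\[
f^{(j)}(0)=0,\quad|f^{(j)}(1)|\lesssim\bar\delta\quad(0\le j<\mu),\qquad|f^{(2\mu)}|\lesssim\tau^{2\mu}.
\]
By Hermite interpolation, $|f|\lesssim\tau^{2\mu}+\bar\delta$ on $[0,1]$.

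The curve $c_t$ depends smoothly on $v(t)$, so \eqref{eq:zeta} applies with $r=t$, for almost every $t$. As $B$ is skew, it yields
\[
|\dot\delta|\lesssim\bar\delta+(\tau^{2\mu}+\bar\delta)\,|u\wedge v| .
\]
Since $v(t)=(t-t_0)\bar u+O(\theta\tau)$, we have $\int_I|u\wedge v|\lesssim\theta\tau^2$. Integrating from $\delta(t_0)=0$ and absorbing the terms in $\bar\delta$, we get $\bar\delta\lesssim\theta\tau^{2\mu+2}$. Finally $|S(w_I)|\lesssim|\delta(t_0+\tau)|$.
\end{proof}

\begin{proposition}\label{prop:holder}
Let $p$ be a correction exponent such that $\beta=\frac{(2\mu+2)p-1}{2-p}\in(0,1)$. Then $u$ is $\beta$-H\"older. In particular, $u$ is H\"older with exponent $\frac{\mu}{2\mu+3}\ge\frac15$.
\end{proposition}

\begin{proof}
By \eqref{eq:cut} and Lemma~\ref{lem:chord}, $\theta\lesssim\tau+\tau^\beta$, and Campanato's criterion applies. The last statement follows from Lemma~\ref{lem:corr}.
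\end{proof}

\subsection{Cheaper corrections}
We now know that $u$ is continuous. Differentiating $B(\gamma(t))=0$ gives $X_{u(t)}B(\gamma(t))=0$ for all $t$. By \eqref{eq:bianchi}, the \emph{Legendre form}
\[
\ell_t(a,b)=(X_aB)_{\gamma(t)}(b,u(t))
\]
is then symmetric in $a,b\in\R^k$.

\begin{lemma}\label{lem:cheap}
\emph{(i)} If $\mu=1$ and the function $(t,v)\mapsto\ell_t(v,v)$ takes both signs, then $1/2$ is a correction exponent.

\emph{(ii)} If $\mu=2$, then $2/7$ is a correction exponent.
\end{lemma}

\begin{proof}
Let $(m,p)=(2,1/2)$ in case (i) and $(m,p)=(4,2/7)$ in case (ii). For every short $I$ and small $\eps>0$ we shall find variations $w_\pm$, each supported in an interval disjoint from $I$, such that
\begin{equation}\label{eq:wpm}
\pm S(w_\pm)\gtrsim\eps^m,\qquad L(\gamma_{rw_\pm})\le T+C\eps^{mp}\quad\text{for }r\in[0,1].
\end{equation}
This suffices. Given $w$ supported in $I$, take $\eps^m=K|S(w)|$ with $K$ large, and choose the sign opposite to that of $S(w)$. Lift $x+w+rw_\pm$ forward from $\gamma(0)$ and backward from $\gamma(T)$, up to a time lying between the two supports. The gap between the two lifts has opposite signs for $r=0$ and $r=1$, so it vanishes for some $r$. We obtain a curve from $\gamma(0)$ to $\gamma(T)$ of length at most $T-|I|+L(\gamma_w|_I)+C|S(w)|^p$.

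In the constructions below we fix in advance two disjoint locations for each of $w_\pm$, so that one of them avoids $I$.

(i) Take $w_\pm=\eps\phi(t)v$, where the bump function $\phi$ is supported in an interval on which $\pm\ell_t(v,v)>0$. Then \eqref{eq:wpm} follows from \eqref{eq:S} and \eqref{eq:taylor}.

(ii) Let $t_*\in(0,T)$ be a time of order $2$. The $2$-form $\Omega(v)=X_v^2B(\gamma(t_*))$ on $\R^k$ has quadratic coefficients and is nonzero. It is closed, as one sees by applying $X_v$ to \eqref{eq:bianchi}. Thus $\omega=\Omega(v)(v,dv)$ satisfies $d\omega=4\Omega$, and there is a smooth loop $c:[0,1]\to\R^k$, based at $0$, with $\int_c\omega>0$.

Let $\sigma=\eps^{1/2}$, and let $w(t)=\eps\,c((t-t_*)/\sigma)$ on $[t_*,t_*+\sigma]$ and $w=0$ elsewhere. Insert \eqref{eq:taylor} and $\rho_r=\rho_0+O(\eps)$ in \eqref{eq:S}, and separate the terms containing $u$ and $\dot w$. This gives
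\[
\frac{d}{dr}S(rw)=a_\eps r^2+\frac{r^3\eps^4}{2}\rho_0(t_*)\int_c\omega+O(\eps^4\sigma),\qquad|r|\le1,
\]
with $a_\eps$ independent of $r$. Hence $S(w)+S(-w)\gtrsim\eps^4$, and one of $w,-w$ can serve as $w_+$. Reversing $c$ gives $w_-$. By Proposition~\ref{prop:holder}, $u$ is $\frac27$-H\"older, so that $\int g_\gamma(u,\dot w)=O(\eps\sigma^{2/7})$. For $|r|\le1$ it follows that
\[
L(\gamma_{rw})-T\lesssim\eps\sigma^{2/7}+\eps^2/\sigma+\eps\sigma+|S(rw)|\lesssim\eps^{8/7}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Proposition~\ref{prop:holder} gives an exponent at least $1/3$ if $\mu\ge3$. In the two cases of Lemma~\ref{lem:cheap} it gives $2/3$ and $5/12$. Replacing $z$ by $-z$ if needed, we may thus assume that
\[
\mu=1,\qquad\ell_t\ge0\quad\text{for all }t .
\]
Suppose that $u$ is not $\frac13$-H\"older. We rescale at the worst scale, as in Simon's proof of the Schauder estimates \cite{Simon}.

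\medskip
\emph{Step 1: blow-up.} Let $\omega_n(r)=r^{1/3}+r^{1/5}/n$ and $K_n=\sup_{t\ne t'}|u(t)-u(t')|/\omega_n(|t-t'|)$. These numbers are finite and tend to infinity. Choose $t_n$ and $\tau_n>0$ such that
\[
\theta_n:=|u(t_n+\tau_n)-u(t_n)|\ge\tfrac12K_n\,\omega_n(\tau_n).
\]
Then $\tau_n\to0$, $\theta_n\to0$ and $\tau_n=o(\theta_n^3)$. We pass to subsequences freely and write $\tau,\theta$ for $\tau_n,\theta_n$.

If $\min\{t_n,T-t_n\}/\tau\to\infty$ (the \emph{interior case}), let $\bar t=t_n$ and $J=\R$. Otherwise (the \emph{boundary case}) we may assume by symmetry that $t_n/\tau$ is bounded, and we let $\bar t=0$ and $J=[0,\infty)$. Set $e=u(\bar t)$, and define $Y_n$ by
\[
x(\bar t+\tau s)=x(\bar t)+\tau\big(se+\theta Y_n(s)\big).
\]
We have $Y_n(0)=Y_n'(0)=0$ and $|Y_n'(s)-Y_n'(s')|\le2\max\{|s-s'|^{1/3},|s-s'|^{1/5}\}$. So $Y_n\to Y$ in $C^1_{\rm loc}(J)$, where $Y'$ is not constant and grows at most like $|s|^{1/3}$. We shall reach a contradiction by proving that $Y$ is a polynomial. All estimates below are uniform in $n$ and for $s$ in compact subsets of $J$.

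\medskip
\emph{Step 2: the constraint.} Let $B_1(a)=X_aB(\gamma(\bar t))$ and $B_2(a,b)=X_aX_bB(\gamma(\bar t))$. Recall that $B_1(e)=0$ and that $B_2$ is symmetric. Expand the identity $B(\gamma(\bar t+\tau s))=0$ to second order and divide by $\theta\tau$. Since $\tau\le\theta^2$, we find
\begin{equation}\label{eq:constraint}
B_1(Y_n(s))+\tau sB_2(e,Y_n(s))=-\frac{\tau s^2}{2\theta}B_2(e,e)+O(\theta\tau).
\end{equation}
Equip $\R^k$ with the Euclidean norm
\[
\|v\|_n^2=|v|^2+\tau^{-2}|B_1(v)|^2 .
\]
By \eqref{eq:constraint}, the function $y_n(s)=Y_n(s)-s^2Y_n(1)$ satisfies $\|y_n(s)\|_n\lesssim1$.

If $\|a\|_n\le1$, then $X_aB(\gamma(\bar t+\tau s))=B_1(a)+\tau sB_2(e,a)+O(\theta\tau)$, and this form has size $O(\tau)$. Also $u(\bar t+\tau s)=e+O(\theta)$. Hence, for $\|a\|_n,\|b\|_n\le1$,
\[
\ell_{\bar t+\tau s}(a,b)=\big[B_1(a)+\tau sB_2(e,a)\big](b,e)+O(\theta\tau).
\]
Since $\ell_t$ is symmetric, the skew part of the first term on the right is $O(\theta\tau)$. Write its symmetric part as $\theta\tau(P_n+sQ_n)$, and identify forms with operators by means of $\|\cdot\|_n$. Evaluating \eqref{eq:constraint} on $(b,e)$, we obtain
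\begin{equation}\label{eq:pencil}
P_n+sQ_n=\frac{\ell_{\bar t+\tau s}}{\theta\tau}+O(1),\qquad(P_n+sQ_n)\,y_n(s)=\pi_n(s)+O(1),
\end{equation}
where $\pi_n$ is a polynomial of degree at most three.

\medskip
\emph{Step 3: stiff directions.} We claim that there are $\|\cdot\|_n$-orthogonal splittings $\R^k=V_n\oplus W_n$ such that
\begin{itemize}
\item[(a)] the forms $P_n$ and $Q_n$ are $O(1)$ on $W_n\times W_n$;
\item[(b)] the component $y_n^V$ of $y_n$ in $V_n$ satisfies $s\,y_n^V(s)=\tilde\pi_n(s)+o(1)$, for some polynomials $\tilde\pi_n$ of degree at most $k+3$.
\end{itemize}

In the interior case, $\ell_t\ge0$ implies that for every $R>0$ there is $C_R$ with $P_n\pm RQ_n\ge-C_R$ for large $n$. As in Glaeser's inequality \cite{Gla}, this bounds the derivative by the function:
\begin{equation}\label{eq:glaeser}
R^2\,Q_n(a,b)^2\le(P_n+C_R)(a,a)\,(P_n+C_R)(b,b).
\end{equation}
Let $V_n$ and $W_n$ be spanned by the eigenvectors of $P_n$ whose eigenvalues tend to $+\infty$ and stay bounded, respectively. Then (a) holds. Let $E=(P_n|_{V_n})^{1/2}$, so that $E^{-1}\to0$. By \eqref{eq:glaeser}, the blocks of $Q_n$ satisfy $E^{-1}Q_n^{VW}=O(1)$ and, since $R$ is arbitrary, $N:=E^{-1}Q_n^{VV}E^{-1}\to0$. The $V_n$-component of \eqref{eq:pencil} gives
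\[
y_n^V(s)=E^{-1}(1+sN)^{-1}\big(E^{-1}\pi_n^V(s)+O(1)\big).
\]
By Cramer's rule, $\det(1+sN)\,y_n^V(s)$ is a polynomial of degree at most $k+2$, up to $o(1)$. Since the determinant tends to $1$ and $y_n^V$ is bounded, (b) follows.

In the boundary case, $B_1$ and $\ell_0$ do not depend on $n$. By symmetry, $\ell_0(a,b)=0$ as soon as one argument lies in $\ker B_1$. Thus $|\ell_0(a,b)|\lesssim|B_1(a)||B_1(b)|$, and $P_n=\ell_0/(\theta\tau)=O(\tau/\theta)$. Let $V_n$ and $W_n$ be spanned by the eigenvectors of $Q_n$ with unbounded and bounded eigenvalues, respectively. Then (a) holds, and (b) follows by applying $(Q_n|_{V_n})^{-1}$ to \eqref{eq:pencil}.

\medskip
\emph{Step 4: soft directions.} Let $v_n\in W_n$, with $\|v_n\|_n\le1$ and $v_n\to v$. For $\phi$ smooth and compactly supported in the interior of $J$, consider the variation
\[
w(\bar t+\tau s)=\theta\tau\,\phi(s)\,v_n .
\]
By (a) and \eqref{eq:pencil}, $\ell_t(w,w)=O(\theta^3\tau^3)$. Moreover $B(w,\dot w)=0$, since $w$ and $\dot w$ are parallel. So \eqref{eq:S} and \eqref{eq:taylor} give $S(w)=O(\theta^3\tau^4)$, whence
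\[
|S(w)|^{1/3}\lesssim\theta\tau^{4/3}=o(\theta^2\tau).
\]
Apply \eqref{eq:corr} with $p=1/3$. Freezing the metric at $\gamma(\bar t)$ in the terms containing $\dot w$, and replacing $g_{\gamma_w}(u,u)$ by $1$, produces errors $O(\theta\tau^2)$. Dividing by $\theta^2\tau$ and writing $g_\infty=\lim g_{\gamma(\bar t)}$, we get
\[
2\int g_\infty(Y',v)\,\phi'+g_\infty(v,v)\int\phi'^2\ \ge\ 0 .
\]
As $\phi$ can be multiplied by any real number, $g_\infty(Y,v)$ is an affine function.

Let $W$ be the span of the limits of $\|\cdot\|_n$-orthonormal bases of $W_n$. We have just shown that the $g_\infty$-orthogonal projection of $Y$ on $W$ is affine. The $W_n$-component of $y_n$ tends to zero in $\R^k/W$, so by (b) the image of $sY(s)$ in $\R^k/W$ is a polynomial. Hence $sY(s)$ is a polynomial. It vanishes at $s=0$, so $Y$ is a polynomial too. This contradiction proves the theorem.\qed

\section{The real-analytic case in dimension three}\label{sec:analytic}

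\begin{theorem}\label{th:analytic}
Let $\Delta$ be a real-analytic bracket-generating distribution of rank two on a three-dimensional manifold, with a smooth metric. Then every geodesic $\gamma:[0,T]\to M$ is $C^{1,1/2}$ on $[0,T]$ and locally $C^{1,1}$ on $(0,T)$.
\end{theorem}

We use the following result of \cite{BFPR}: under these assumptions, an abnormal curve of finite length is contained in a semianalytic curve.

\begin{proof}
Consider a short minimizing arc around a given time. We may assume that it is not normal, so that it is abnormal and $\mu\ge1$. Choose analytic coordinates $(t,y,z)$, centered at the given point, in which
\[
X_1=\partial_t+A(t,y,z)\partial_z,\qquad X_2=\partial_y,\qquad A(t,0,z)=0,
\]
and $\gamma$ is tangent to $X_1$ at the origin. Then $B(e_1,e_2)=-\partial_yA$. By Theorem~\ref{th:main} and \cite{BFPR}, the arc is a $C^1$ graph $(t,y(t),z(t))$, and $y(t)=o(t)$ is a convergent Puiseux series on each side of $0$ on which it is defined.

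If $y=O(t^2)$, the arc is $C^{1,1}$ near the origin. Otherwise, after a reflection in $t$ if needed, there is a rational $m\in(1,2)$ such that
\[
y(t)=(a_\pm+o(1))|t|^m\quad\text{as }t\to0^\pm,\qquad a_+\ne0 .
\]
At an endpoint only the side $t>0$ is present. We must show that the origin is an endpoint and that $m=3/2$.

The function $A(t,y,0)$ is not identically zero, since $\{z=0\}$ is not an integral surface. Give $t$ and $y$ the weights $1$ and $m$, and let $A_0(t,y)$ be the part of $A(t,y,0)$ of lowest weighted degree $d$. As $A_0(t,0)=0$, the polynomial $\partial_yA_0$ is nonzero.

Along the arc over $[0,\tau]$ and along its lifted chord, $|dz/dt|\lesssim\tau^d+|z|$, so $|z|\lesssim\tau^{d+1}$. The excess of this arc is comparable to $\tau^{m-1}\gg\tau$. Therefore \eqref{eq:cut} and Lemma~\ref{lem:corr} give
\begin{equation}\label{eq:degree}
d+1\le(2m-1)(\mu+2).
\end{equation}

For $1\le j\le\mu$, the derivative $\partial_y^jA$ vanishes along $\gamma$, so $\partial_y^jA(t,y(t),0)=O(|t|^{d+1})$. Hence $a_\pm$ is a root of $\partial_yA_0(\pm1,\cdot)$ of multiplicity at least $\mu$. By weighted homogeneity, the complex numbers
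\[
a_+e^{2\pi ilm}\quad(l\in\mathbb Z),\qquad\text{and also }a_-e^{i\pi m}\text{ at an interior point,}
\]
are roots of $\partial_yA_0(1,\cdot)$ of multiplicity at least $\mu$. If three of them were distinct, we would have $d\ge m(3\mu+1)$. Then \eqref{eq:degree} would give $m(3-\mu)\ge\mu+3$, which is impossible for $m<2$ and $\mu\ge1$.

So $m$ has denominator two, that is, $m=3/2$. At an interior point, $-ia_-$ would be a third root besides $\pm a_+$. The origin is therefore an endpoint.
\end{proof}

For the orthonormal frame $\partial_y$, $\partial_t+(y^2-t^4)^2\partial_z$, short arcs of the curve $(t,t|t|,0)$ around $t=0$ are minimizing \cite[Section~1]{CLN}. Thus $C^{1,1}$ cannot be replaced by $C^2$. We do not claim that the exponent $1/2$ at the endpoints is optimal.

\begin{corollary}
In corank one, if two geodesics $\gamma,\bar\gamma$ coincide on $[0,t_0]$ with $t_0>0$, then $|\gamma(t_0+h)-\bar\gamma(t_0+h)|=O(h^{4/3})$ in coordinates. In the setting of Theorem~\ref{th:analytic}, the bound is $O(h^2)$.
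\end{corollary}

\begin{proof}
The two curves have the same position and velocity at $t_0$.
\end{proof}

\section{Optimality of the exponent}\label{sec:example}

\begin{theorem}\label{th:example}
There is a smooth function $A$ on $\R^2$ such that the orthonormal frame
\[
X_1=\partial_t+A(t,y)\partial_z,\qquad X_2=\partial_y
\]
defines a structure of step at most five on $\R^3$ with the following property. It has a length minimizer which, for every $\beta>1/3$, fails to be $C^{1,\beta}$ on every neighborhood of one of its interior points.
\end{theorem}

The product with a Euclidean space gives the same conclusion in corank one in every dimension. The minimizer has infinitely many rounded corners, of angle $\theta_i$ and width slightly larger than $\theta_i^3$. A similar mechanism limits the regularity of square roots of smooth functions \cite{Gla,BBCP}. The treatment of backtracking competitors follows the method of \cite{LS}, and squared constraints such as the term $P^2$ below appear in \cite{CJMRSSS,RSS,CLN}.

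\subsection{The construction}
Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $i\ge1$ let
\[
\sigma_i=t-2^{-i},\qquad R_i=2^{-i-4},\qquad\kappa_i=2^{-i^2},\qquad\chi_i=\chi(\sigma_i/2R_i).
\]
The \emph{blocks} $I_i=\{|\sigma_i|\le4R_i\}$ are disjoint. We choose positive numbers $c_1,\theta_1,c_2,\theta_2,\dots$ in this order, each small enough in terms of its index and of the preceding ones. All the conditions imposed below are of this form. In this section the constants in $\lesssim$ are absolute, and $C_i$ denotes a constant depending only on $i$. Set $\tau_i=\theta_i^{3-1/i}$ and
\[
\psi_i=\sqrt{\kappa_i^2\sigma_i^4+\theta_i^2(\sigma_i^2+\tau_i^2)},\qquad
\varphi=\sum_i\chi\Big(\frac{\sigma_i}{R_i}\Big)\Big(\psi_i-\kappa_i\sigma_i^2-\frac{\theta_i^2}{2\kappa_i}\Big),\qquad
\Psi=\sum_i\chi_i\psi_i .
\]
With $P=(y-\varphi+\Psi)^2-\Psi^2$, define
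\[
A=P^2+\sum_ic_i\chi_i\Big(\tfrac13(y-\varphi+\psi_i)^3-\psi_i^2\,(y-\varphi+\psi_i)\Big).
\]

As $\theta_i\to0$, the functions $\varphi-\psi_i$, $\psi_i^2$, $\varphi-\Psi$ and $\Psi^2$ converge in $C^\infty(I_i)$ to $-\kappa_i\sigma_i^2$, $\kappa_i^2\sigma_i^4$, $-\chi_i\kappa_i\sigma_i^2$ and $\chi_i^2\kappa_i^2\sigma_i^4$. For small parameters, $A$ is therefore smooth, with absolute $C^2$ bounds near the origin. Since $\partial_y^4A=24$, the step is at most five.

The function $\varphi$ is $C^1$, and $|\varphi'|\lesssim\theta_i$ on $I_i$. Moreover $\varphi'(2^{-i})=0$ and $\varphi'(2^{-i}+\tau_i)\ge\theta_i/2$. So $\varphi'$ is not $\beta$-H\"older near $0$ for any $\beta>1/3$, and the same holds for the unit tangent to its graph. In terms of $w=y-\varphi(t)$, we have $P=w(w+2\Psi)$ and
\begin{equation}\label{eq:G}
G:=A(t,y)-A(t,\varphi(t))=P^2+\sum_ic_i\chi_i\big(\psi_iw^2+\tfrac13w^3\big).
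\end{equation}

\subsection{Proof of Theorem~\ref{th:example}}
Let $T=\frac{11}{8}2^{-j}$, which lies midway between two blocks. We claim that, for some $j$, the lift of the graph of $\varphi|_{[-T,T]}$ is minimizing. If not, for every $j$ there is a strictly shorter unit-speed plane curve $x(s)=(t(s),y(s))$ with the same endpoints as the graph and with
\begin{equation}\label{eq:zero}
\int G\,\dot t\,ds=0 .
\end{equation}
The notation $o(\cdot)$ refers to $j\to\infty$.

\medskip
\emph{Step 1: reduction to a graph.} For the moment, replace $\varphi$ by $0$ outside $[-T,T]$. Let $e(t)=(e_1,e_2)$ be the unit tangent to the graph, and let $D=\int|\dot x-e(t(s))|^2ds$. We have
\[
e\cdot\dot x=\sqrt{1+\varphi'^2}\,\dot t+e_2\dot w,\qquad|\dot w|\le\sqrt{1+\varphi'^2}\,|\dot x-e| .
\]
Since $x$ is shorter than the graph, it follows that
\begin{equation}\label{eq:gain}
0<D<-2\int e_2\,\dot w\,ds,\qquad D\lesssim\theta_j^2T,\qquad\max|w|\lesssim\sqrt D .
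\end{equation}

Call $s$ a \emph{record time} if $t(s)=\max_{[0,s]}t<T$. The other times form intervals $J$ at whose two ends $t$ takes the same value. On such an interval $|J|\lesssim\int_J|\dot x-e|$, so $\sum|J|\lesssim D$ by the Cauchy--Schwarz inequality. In particular $x$ never meets the blocks $I_l$ with $l<j$, and the truncation of $\varphi$ has no effect.

Let $W(t)$ be the value of $w$ at the first time at which the abscissa equals $t$. Write $dW=a(t)\,dt+\nu$, where $a=\dot w/\dot t$ is the contribution of the record times with $|\dot x-e|\le1/j$, and the measure $\nu$ collects the rest. The remaining times have measure $O(j^2D)$. By \eqref{eq:gain}, writing $|\nu|$ for the total variation,
\begin{equation}\label{eq:graph}
|\nu|\lesssim j^2D,\qquad\int a^2dt\le\big(1+O(\tfrac1j)\big)D,\qquad-2\int e_2\,a\,dt\ge\big(1-O(\tfrac1j)\big)D .
\end{equation}
Since $\sum_i2^{-i}\le1$, there is an index $i\ge j$, fixed from now on, such that
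\begin{equation}\label{eq:block}
-2\int_{I_i}e_2\,a\,dt\ \ge\ (1-o(1))\int_{I_i}a^2dt+\frac{D}{i2^i}.
\end{equation}

Let $\cP_l=c_l\int\chi_l\psi_lW^2dt$ and $\cP=\int P^2dt+\sum_{l\ge j}\cP_l$, where $P$ is evaluated at $w=W(t)$. Let $\Gamma$ be the maximum of $|\partial_yA|$ along $x$. A function of $t$ alone has zero integral against $\dot t\,ds$ on each interval $J$. So $J$ contributes $O(|J|^2(\Gamma+|J|))$ to \eqref{eq:zero}.

If $\Gamma$ is much larger than $D$, then $|\partial_yA|\ge\Gamma/2$ on a set of record times whose abscissas have measure $\gtrsim\Gamma$. On the other hand, $(\partial_yA)^2\lesssim P^2+\sum_lc_l\chi_l\psi_lw^2+w^4$, and $w^4\lesssim D^2$. Hence $\Gamma\lesssim\cP^{1/3}+D$ in all cases. With $W_-=\max\{-W,0\}$, equations \eqref{eq:G} and \eqref{eq:zero} give
\begin{equation}\label{eq:flux}
\cP-\sum_{l\ge j}\frac{c_l}3\int\chi_lW_-^3\,dt\ \lesssim\ D^2\cP^{1/3}+D^3 .
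\end{equation}

\medskip
\emph{Step 2: a lower bound for $\cP_i$.} We drop the index $i$ from the parameters. On $I_i$ we use the \emph{rescaled} variable $\xi=\kappa\sigma/\theta$, and we divide $\psi,\varphi,W,\nu$ by $\theta^2/\kappa$ and $a,e_2$ by $\theta$, keeping the same names. Put
\[
\tilde D=\kappa D/\theta^3,\qquad\eps=\kappa\theta^{2-1/i},\qquad\varrho=\kappa R/\theta,\qquad H=\sqrt{\xi^2+\eps^2}.
\]
Then $|\nu|\le C_i\theta\tilde D$, and
\[
\psi=\sqrt{\xi^4+\xi^2+\eps^2},\qquad\varphi=\chi(\xi/\varrho)\big(\psi-\xi^2-\tfrac12\big),\qquad e_2=\frac{\varphi'}{\sqrt{1+\theta^2\varphi'^2}} .
\]
The identity $\psi-H=\xi^4/(\psi+H)$ shows that $(\psi-H)''=O(|\xi|)$ for $|\xi|\le1$. Together with $\psi-\xi^2-\frac12=(\eps^2-\frac14)/(\psi+\xi^2+\frac12)$, this gives
\begin{equation}\label{eq:phi}
|\varphi'|+|\varphi''-H''|\lesssim(1+|\xi|)^{-3}.
\end{equation}
By \eqref{eq:block} and the Cauchy--Schwarz inequality, $\int a^2d\xi\lesssim1$ on the block, and $\tilde D\le C_i$.

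Let $N^2=\int\chi_i\psi W^2d\xi$. Since $\int e_2'^2/\psi\lesssim\eps^{-2}$, an integration by parts in \eqref{eq:block} gives $\tilde D\le C_iN/\eps$; the term $O(|\nu|)$ is absorbed. Now let $0<r\le1$, split $e_2=\chi(\xi/r)e_2+(1-\chi(\xi/r))e_2$, and integrate by parts in the second term only. This gives $\tilde D\le C_i\big((r\tilde D)^{1/2}+N/r\big)$. Taking for $r$ a small multiple of $\tilde D$, we conclude that
\begin{equation}\label{eq:N}
\eps\tilde D\le C_iN,\qquad\tilde D^2\le C_iN .
\end{equation}
Since $\cP_i=c\,\theta^7\kappa^{-4}N^2$, we obtain $C_i\cP_i\ge c\,\theta^5D^2$ and $C_i\cP_i\ge c\,\theta^{-1/i}D^3$. By the choice of $\theta_i$,
\begin{equation}\label{eq:Pi}
\cP_i\ge\theta_i^6D^2,\qquad D^3=o(\cP_i).
\end{equation}

\medskip
\emph{Step 3: the other blocks.} In this step we use the original variables. We claim that
\begin{equation}\label{eq:others}
\int\chi_lW_-^3\le\tfrac52\int\chi_l\psi_lW^2+C_lD^2\qquad(l\ge j),
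\end{equation}
and that the last term can be omitted if $l<i$. For $l<i$ this is clear, because $|W|\le C_i\theta_i^{3/2}\le\min\psi_l$.

In general, let $m$ be the supremum of $W_-$ over the points of $I_l$ where $W_-\ge2\psi_l$, and let $m=0$ if there are none. Then
\begin{equation}\label{eq:cubic}
W_-^3\le2\psi_lW^2+m^2(m-2\psi_l)_+\qquad\text{on }I_l .
\end{equation}
Let $K$ be a large absolute constant, and let $K_l$ be large in terms of $K$ and $l$. If $m^3\le K_lD^2$, then \eqref{eq:others} follows. Otherwise, $m^4\lesssim D^2$ forces $m\lesssim1/K_l$, so $r=K\sqrt{m/\kappa_l}$ is at most $R_l$. The points that define $m$ lie in $\{|\sigma_l|\le r\}$. By \eqref{eq:graph}, the oscillation of $W$ on this interval is $O(\sqrt{Dr}+j^2D)$, which is at most $m/2$. Thus $\int\chi_l\psi_lW^2\gtrsim K^3m^{7/2}\kappa_l^{-1/2}$. The last term of \eqref{eq:cubic} has integral $O(m^{7/2}\kappa_l^{-1/2})$, and \eqref{eq:others} follows again.

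We choose the $c_l$ so that $\sum_{l>i}c_lC_l\le\theta_i^7$ for every $i$. Then \eqref{eq:flux}, \eqref{eq:Pi} and \eqref{eq:others} give
\begin{equation}\label{eq:one}
(3-o(1))\int\chi_i\psi_iW^2\le\int\chi_iW_-^3 .
\end{equation}

\medskip
\emph{Step 4: the depth of the competitor.} We return to the rescaled variables on $I_i$, and define $m$ as in Step~3 in these variables. Since $\psi\ge|\xi|$, inequalities \eqref{eq:cubic} and \eqref{eq:one} yield
\begin{equation}\label{eq:Nm}
N^2\le\big(\tfrac12+o(1)\big)m^4 .
\end{equation}
In particular $m>0$, hence $m\ge2\eps$ and $\theta^2=o(m)$. By \eqref{eq:N}, also $|\nu|=o(m)$. Choose $\xi_1$ such that
\[
W(\xi_1)=-(1-o(1))m,\qquad|\xi_1|\le\psi(\xi_1)\le m/2 .
\]
By \eqref{eq:gain}, $m\le C_i\theta^{-1/2}\le\varrho$. If $m$ were large, the bound $\int a^2\lesssim1$ would give $W_-\ge m/2$ on $[-m,m]$. Then $N^2\gtrsim m^5$, against \eqref{eq:Nm}. So along a subsequence $m\to m_0<\infty$ and $\xi_1\to\xi_0$, with $|\xi_0|\le m_0/2$. Finally, \eqref{eq:block} becomes
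\begin{equation}\label{eq:energy}
(1-o(1))\int a^2+2\int\varphi'a\le o(m).
\end{equation}

The limit profiles are $\psi_0=|\xi|\sqrt{1+\xi^2}$ and $\varphi_0=\psi_0-\xi^2-\frac12$. For $|\xi|=\sinh v$ we have $\varphi_0=-\frac12e^{-2v}$ and $|\varphi_0'|=e^{-2v}/\cosh v$. Writing $\varphi_0''=2\delta_0-\rho_0$, we find $\rho_0=2-(3|\xi|+2|\xi|^3)(1+\xi^2)^{-3/2}$. Therefore
\begin{equation}\label{eq:profile}
\int\varphi_0'^2\le\tfrac12,\qquad\varphi_0\le\min\{0,|\xi|-\tfrac12\},\qquad0\le\rho_0\le2,\qquad\int\rho_0=2 .
\end{equation}

\medskip
\emph{Step 5: $m_0>1/4$.} Let $\eta=\chi(\xi/\varrho)\big(\operatorname{sign}(\xi-\xi_1)-H'\big)$. Since $|H'|\le1$,
\[
\int\eta^2\le2\int\big(1-\operatorname{sign}(\xi-\xi_1)H'\big)=4H(\xi_1)\le2m .
\]
Using $(1-o(1))a^2\ge2\eta a-(1+o(1))\eta^2$ in \eqref{eq:energy}, we get $\int(\varphi'+\eta)a\le(1+o(1))m$.

Write $(\varphi'+\eta)'=2\delta_{\xi_1}-\rho$. The function $\rho$ is supported in $\{\chi_i=1\}$. By \eqref{eq:phi} and the line before it, $\rho=O((1+|\xi|)^{-3})$, $\rho=2+O(|\xi|)$ near $0$, and $\rho\to\rho_0$ uniformly. Integrating by parts gives $-\int\rho W\ge(1-o(1))m$. The negative part of $\rho$ contributes $o(N)=o(m)$ to this integral. Hence
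\[
(1-o(1))m^2\le\Big(\int\rho_+W_-\Big)^2\le\int\frac{\rho^2}{\max\{\psi,m/2\}}\ \int\chi_i\max\{\psi,m/2\}\,W_-^2 .
\]
Where $\psi\le m/2$ we have $W_-\le m$. So the last integral is at most $N^2+m^4/4\le(\frac34+o(1))m^4$. The previous one is $O(1/m)$, which shows that $m_0>0$. If $m_0\le1$, then by \eqref{eq:profile} its limit is at most
\[
\int_{-1/2}^{1/2}\frac{4\,d\xi}{\max\{|\xi|,m_0/2\}}=8\Big(1+\log\frac1{m_0}\Big).
\]
Thus $6m_0^2(1+\log(1/m_0))\ge1$. This fails for $m_0\le1/4$, where the left-hand side is less than $0.9$.

\medskip
\emph{Step 6: conclusion.} Let $Y=\varphi+W$, so that $dY=(\varphi'+a)\,d\xi+\nu$. By \eqref{eq:energy} and \eqref{eq:profile}, $\int(\varphi'+a)^2\le\frac12+o(1)$. For $r>|\xi_0|$, consider the probability density $f=|\xi|/r^2$ on $[-r,r]$, with distribution function $F$. Direct computations give
\[
\int\big(\mathbf 1_{\xi>\xi_1}-F\big)^2=\frac{4r}{15}+\frac{|\xi_1|^3}{3r^2},\qquad
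\int\frac{f^2}{\psi_0}=\frac{2(\sqrt{1+r^2}-1)}{r^4}.
\]
We bound $\int fY-Y(\xi_1)=\int(\mathbf 1_{\xi>\xi_1}-F)(\varphi'+a)+o(1)$ and $\int fW$ by the Cauchy--Schwarz inequality. Using \eqref{eq:Nm}, we obtain in the limit
\begin{equation}\label{eq:final}
m_0+\int f\varphi_0-\varphi_0(\xi_0)\le\frac{(\sqrt{1+r^2}-1)^{1/2}}{r^2}\,m_0^2+\Big(\frac{2r}{15}+\frac{|\xi_0|^3}{6r^2}\Big)^{1/2}.
\end{equation}
For $r=\sinh v$ we have $\int f\varphi_0=-(4v-1+e^{-4v})/(16r^2)$. This increases with $r$, and it is larger than $-\frac1{10}$ for $r\ge\sqrt3$.

If $m_0\le\frac65$, take $r=\sqrt3$. The last square root in \eqref{eq:final} is less than $\frac12$, and $\varphi_0(\xi_0)\le\frac{m_0-1}2$. So $\frac{m_0}2-\frac1{10}\le\frac{m_0^2}3$, which is false on $[\frac14,\frac65]$.

If $m_0>\frac65$, take $r=\frac32m_0^2$. Then $|\xi_0|\le r/2$, and \eqref{eq:final} gives
\[
m_0-\tfrac1{10}\le m_0^2r^{-3/2}+\sqrt{r/6}<\tfrac12+\tfrac{m_0}2 ,
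\]
that is, $m_0<\frac65$. Both cases are impossible, and the theorem is proved.\qed

\end{document}
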